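\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.07in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bz}{\mathbf z}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{\bf On the largest critical percolation cluster in a high-dimensional box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Consider critical bond percolation on $\Z^d$ in the mean-field regime $d>6$. In 1997 Aizenman showed that the largest cluster in a box of side length $L$ has size at most of order $L^4\log L$. We prove a matching lower bound, for both bulk and free boundary conditions. For bulk boundary conditions we prove that the size divided by $L^4\log L$ converges almost surely, and we identify the limit.

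\section{Introduction}

This paper determines the size of the largest critical percolation cluster in a large box above the upper critical dimension. Such a box meets many clusters in about $L^4$ points each, and we find that the largest one exceeds this scale by exactly one logarithm.

\begin{thm}\label{thm:order}
Let $d>6$ and consider critical bond percolation on $\Z^d$ satisfying \eqref{H1}. Let $M_L$ be the largest number of points of $\Lambda_L=[-L,L]^d\cap\Z^d$ that belong to a single cluster, and let $M_L^\circ$ be the size of the largest cluster of the configuration restricted to $\Lambda_L$. There exist positive constants $c$ and $C$ such that, almost surely,
\[
cL^4\log L\le M_L^\circ\le M_L\le CL^4\log L
\]
for all sufficiently large $L$.
\end{thm}

The lattice may be the nearest-neighbour lattice or a \textbf{spread-out} lattice, in which all pairs of points within some fixed distance are adjacent. The quantities $M_L$ and $M_L^\circ$ correspond to \textbf{bulk} and \textbf{free} boundary conditions. We write $\preceq$, $\succeq$ and $\asymp$ for inequalities and equalities up to positive constants that depend only on the lattice, and set $\langle x\rangle=1+\|x\|_\infty$. The hypothesis of the theorem is the two-point estimate
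\begin{equation}\tag{H1}\label{H1}
\tau(x,y):=\P_{p_c}(x\lr y)\asymp\langle x-y\rangle^{2-d}\qquad\text{for every }x,y\in\Z^d.
\end{equation}
It is known for sufficiently spread-out lattices with $d>6$ \cite{HHS} and for the nearest-neighbour lattice with $d\ge11$ \cite{Hara,FH}.

The problem goes back to Aizenman \cite{Aiz}. He showed under \eqref{H1} that clusters of size about $L^4$ proliferate, and that $M_L\preceq L^4\log L$ with high probability. Later work has determined the number of spanning clusters and the lower tail of their volume \cite{CHS}, and has given upper bounds on the intersection of a cluster with a general set \cite{AS}. We know of no earlier proof that Aizenman's logarithm is needed. No logarithm appears in two dimensions \cite{BCKS}, or on a high-dimensional torus, where the largest cluster has size of order $L^{2d/3}$ \cite{HH}.

Our second theorem gives the constant. Let $g$ be the Green's function of $-\Delta$ on $\R^d$. We assume that there are constants $A,B>0$ such that, for every $k\ge2$ and all distinct $y_1,\dots,y_k\in\R^d$,
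\begin{equation}\tag{H2}\label{H2}
\lim_{L\to\infty}L^{(d-4)k+6-d}\,\P_{p_c}\bigl(\lfloor Ly_1\rfloor\lr\cdots\lr\lfloor Ly_k\rfloor\bigr)
=A^{2k-3}B^{k-2}\sum_{S}\int\prod_{u\sim v}g(y_u-y_v).
\end{equation}
Here $S$ runs over the trees with leaves $1,\dots,k$ whose other vertices have degree three, and the positions of those other vertices are integrated over $\R^d$. These asymptotics were proven recently by Blanc-Renaudie and Hutchcroft \cite{BH}, for sufficiently large $d$ and for sufficiently spread-out lattices with $d>6$. See also \cite{CCFK} for scaling limits of the cluster.

Let $Q=[-1,1]^d$, and let $\theta_d$ be the supremum of those $\theta>0$ for which
\begin{equation}\label{eq:pde}
v=g*\bigl(\tfrac12v^2+\theta\mathbf 1_Q\bigr)
\end{equation}
has a non-negative locally integrable solution. This is the integral form of $-\Delta v=\frac12v^2+\theta\mathbf 1_Q$. Equations of this kind govern the occupation measure of super-Brownian motion \cite{Iscoe}.

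\begin{thm}\label{thm:constant}
Let $d>6$ and suppose that \eqref{H1} and \eqref{H2} hold. Then $0<\theta_d<\infty$ and, writing $\rho=A^2B/\theta_d$,
\[
\lim_{L\to\infty}\frac{M_L}{L^4\log L}=(d-6)\rho\qquad\text{almost surely.}
\]
Moreover, if $\lambda=\lambda_L\to\infty$ and $\lambda=O(\log L)$, then the expected number of clusters having at least $\lambda L^4$ points in $\Lambda_L$ is $L^{d-6}\exp[-(1+o(1))\lambda/\rho]$.
\end{thm}

Our approach comes from the work of Angel, Hutchcroft, and J\'arai \cite{AHJ} on the local time of branching random walk. They control moments of every order by expanding them over skeleton trees. Their upper bounds come from a recursive inequality obtained by cutting a skeleton at a vertex, and their lower bounds in the critical dimension come from balanced skeletons.

For percolation the skeleton expansion is only an inequality \cite{AN}, and it loses a constant at every vertex. We need moments of order $\log L$, for which this loss is a power of $L$. The limit \eqref{H2} has no such loss, but it concerns only moments of fixed order. We therefore run the recursion on the true moments instead of on single diagrams, and we cut each skeleton only at its most balanced vertex. We then reverse this cut by gluing three clusters together. Each step costs only a polynomial factor in the order of the moment. It follows that moments of large fixed order determine the exponential growth rate of the moments up to order $\log L$.

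\begin{remark}
The upper bound in Theorem~\ref{thm:order} is Aizenman's. The lower bound in that theorem does not use \eqref{H2}. We do not identify the limiting constant for $M_L^\circ$.
\end{remark}

\section{Background}

We fix $d\ge7$, work at $p=p_c$, and assume \eqref{H1} throughout. The parameter $L\ge1$ is a real number.

\subsection{Percolation}

We write $K_x$ for the cluster of $x$. The \textbf{BK inequality} \cite{BK} states that the probability that several increasing events occur on disjoint finite sets of open edges is at most the product of their probabilities. We also use the one-arm bound of Kozma and Nachmias \cite{KN}, which holds under \eqref{H1}:
\begin{equation}\label{eq:arm}
\P(K_0\not\subseteq\Lambda_L)\preceq L^{-2}.
\end{equation}

Let $k\ge 2$ and let $z_1,\dots,z_k$ be points of $\Z^d$, not necessarily distinct. A \textbf{skeleton} for these points consists of the following data:
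\begin{enumerate}
\item a tree with leaves $1,\dots,k$ whose other vertices have degree three;
\item a position in $\Z^d$ for each vertex of the tree, with leaf $i$ placed at $z_i$;
\item for each edge of the tree, an open path between the corresponding positions.
\end{enumerate}
The paths may have length zero, and are required to be edge-disjoint. If the points are connected inside some set, then they have a skeleton inside that set \cite{AN}. Indeed, one adds the points one at a time, following an open path from each new point until it first meets the earlier paths.

\subsection{Convolution estimates}

We write $\tau(x)=\tau(0,x)$. It is a standard consequence of \eqref{H1} that
\begin{equation}\label{eq:conv}
\tau*\tau(x)\preceq\langle x\rangle^{4-d},\qquad\tau*\tau*\tau(x)\preceq\langle x\rangle^{6-d},\qquad\|\tau\|_{3/2}<\infty.
\end{equation}
For $f:\Z^d\to[0,\infty]$ and $q\ge1$ we define the norm at scale $L$ by
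\[
\|f\|_{(q)}=\max\bigl\{\|f\|_\infty,\,L^{-d/q}\|f\|_q\bigr\}.
\]
These norms decrease in $q$, and satisfy H\"older's inequality
\[
\|f_1f_2\|_{(3/2)}\le\|f_1\|_{(3)}\|f_2\|_{(3)},\qquad\|f_1f_2\|_{(1)}\le\|f_1\|_{(3/2)}\|f_2\|_{(3)}.
\]
By \eqref{H1} we have $\|\tau\mathbf 1_{\Lambda_L}\|_1\preceq L^2$ and $\|\tau\mathbf 1_{\Lambda_L^c}\|_{3/2}\preceq L^{2-d/3}$. Applying Young's inequality to these two parts separately gives
\begin{equation}\label{eq:young}
\|\tau*f\|_\infty\preceq L^2\|f\|_{(3)},\qquad
\|\tau*f\|_{(3)}\preceq L^2\|f\|_{(3/2)},\qquad
\|\tau*f\|_{(3/2)}\preceq L^2\|f\|_{(1)}.
\end{equation}

For a non-negative kernel $P$ on $\Z^d$, let $[P]$ be the supremum of the $\ell^{3/2}$ norms of its rows and columns. For every non-negative function $f$ we have
\begin{equation}\label{eq:triangle}
\sum_{w,x,y}f(w)f(x)f(y)P_1(w,x)P_2(x,y)P_3(y,w)\le\|f\|_3^3\,[P_1][P_2][P_3].
\end{equation}
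To see this, bound $f(w)f(x)f(y)$ by the average of the three cubes. Now fix the variable that is cubed, write $P_1P_2P_3=(P_1P_2)^{1/2}(P_2P_3)^{1/2}(P_3P_1)^{1/2}$, and apply H\"older's inequality with exponents $(3,3,3)$ to the sum over the other two variables.

\section{Diagrammatic bounds on moments}

In this section we define the moments that we study and prove the recursive inequalities that they satisfy. Given $f\ge0$, we write $f(K)=\sum_{x\in K}f(x)$ and set
\[
R_k^f(x)=\frac{\E[f(K_x)^k]}{k!},\qquad
R_k^f(x,y)=\frac{\E[\mathbf 1(x\lr y)f(K_x)^k]}{k!},\qquad
U_k^f=\frac1{k!}\,\E\sum_Kf(K)^k,
\]
where the last sum is over all clusters. We omit the superscript when $f=L^{-4}\mathbf 1_{\Lambda_L}$, and in this case write $Z(K)=f(K)$. We add a subscript $L$ when the scale is not clear. Our main object is
\[
u_k(L)=L^{6-d}U_k=\frac{L^{6-d-4k}}{k!}\sum_{z_1,\dots,z_k\in\Lambda_L}\P(z_1\lr\cdots\lr z_k),\qquad k\ge2.
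\]

\begin{lemma}[Recursive inequalities]\label{lem:rec}
For every $f\ge0$ we have
\begin{align}
R^f_k&\le\frac12\sum_{i=1}^{k-1}\tau*\bigl(R^f_iR^f_{k-i}\bigr)&&\text{for }k\ge2,\label{eq:rec1}\\
R^f_k(x,y)&\le\sum_{i=1}^k\sum_wR^f_{k-i}(x,w)R^f_i(w)\tau(w,y)&&\text{for }k\ge1,\label{eq:rec2}\\
U^f_k&\le\sum_{\substack{i_1+i_2+i_3=k\\1\le i_1,i_2,i_3\le k/2}}\sum_wR^f_{i_1}(w)R^f_{i_2}(w)R^f_{i_3}(w)&&\text{for }k\ge3.\label{eq:rec3}
\end{align}
\end{lemma}

\begin{proof}
Expand $f(K)^k$ as a sum over $z_1,\dots,z_k$. Cutting a skeleton at an internal vertex with position $w$ gives three connection events that occur disjointly. We apply the BK inequality and sum over $w$ and over the allocations of the points $z_i$ to the three branches. The factorials in the definitions absorb the number of allocations.

For \eqref{eq:rec1} we cut a skeleton for $x,z_1,\dots,z_k$ at the neighbour of the leaf $x$. For \eqref{eq:rec2} we cut a skeleton for $x,y,z_1,\dots,z_k$ at the neighbour of the leaf $y$. For \eqref{eq:rec3} we cut a skeleton for $z_1,\dots,z_k$ at an internal vertex none of whose branches contains more than $k/2$ leaves. Such a vertex is found by starting at any internal vertex and repeatedly stepping into the branch with more than $k/2$ leaves, for as long as there is one.
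\end{proof}

The next lemma is a version of the bounds of \cite{AN,Aiz}. The first inequality in its proof plays the role of the recursion of \cite{AHJ}.

\begin{lemma}\label{lem:crude}
There exists a constant $C$ such that if $\|f\|_{(3/2)}\le L^{-4}$ then
\[
\|R_k^f\|_{(3)}\le C^kL^{-2}\quad\text{for every }k\ge1,\qquad U_k^f\le C^kL^{d-6}\quad\text{for every }k\ge2.
\]
\end{lemma}

\begin{proof}
Let $a_k=L^2\|R_k^f\|_{(3)}$. Since $R_1^f=\tau*f$, it follows from \eqref{eq:young} and \eqref{eq:rec1} that there is $C_1\ge1$ with
\[
a_k\le C_1\sum_{i=1}^{k-1}a_ia_{k-i}\quad\text{for }k\ge2,\qquad a_1\le C_1.
\]
Thus $a_k$ is at most $C_1^{2k-1}$ times the number of binary plane trees with $k$ leaves, which is at most $4^k$. The second bound follows since $kU_k^f=\sum_xf(x)R^f_{k-1}(x)\le\|f\|_{3/2}\|R_{k-1}^f\|_3$.
\end{proof}

By homogeneity, the lemma also applies to $f=L^{-4}\mathbf 1_{\Lambda_L}$ with a larger constant. In particular
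\[
\bar\rho:=\limsup_{k\to\infty}\,\limsup_{L\to\infty}u_k(L)^{1/k}<\infty.
\]

\section{Upper bounds}

In this section we show that $\bar\rho$, which is defined by taking $L\to\infty$ first, controls the moments of all orders at once. Constants written $C_\sigma$ may depend on $\sigma$ and the lattice, and may change from line to line.

\begin{prop}\label{prop:upper}
For every $\sigma>\bar\rho$ there exist $C_\sigma$ and $L_0$ such that
\[
u_k(L)\le C_\sigma\sigma^k\qquad\text{for every }k\ge2\text{ and }L\ge L_0.
\]
\end{prop}

To close the recursion \eqref{eq:rec3} we must bound the rooted moments $R_j$ by the unrooted ones. The following lemma does this at polynomial cost.

\begin{lemma}[Removing the root]\label{lem:root}
For every $j\ge1$ and $L\ge1$, writing $L'=(1+1/j)L$, we have
\[
L^2\|R_{j,L}\|_{(3)}\preceq j^{d+1}u_{j+1}(L')^{j/(j+1)}.
\]
\end{lemma}

\begin{proof}
If $h\in\Lambda_{L/j}$ then $\Lambda_L+h\subseteq\Lambda_{L'}$. By translation invariance,
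\[
R_{j,L}(x)\le(L'/L)^{4j}R_{j,L'}(x+h)\le e^4R_{j,L'}(x+h).
\]
Hence $R_{j,L}\le e^4\chi*R_{j,L'}$, where $\chi$ is the uniform probability measure on $\Lambda_{L/j}$. Since $|\Lambda_{L/j}|\ge(L/j)^d$, we have $\|\chi\|_q\le(j/L)^{d(1-1/q)}$.

By duality, it suffices to bound $\sum_x\psi(x)R_{j,L}(x)$ for $\psi\ge0$ satisfying either $\|\psi\|_1\le1$ or $\|\psi\|_{3/2}\le L^{-d/3}$. In both cases Young's inequality gives $\|\chi*\psi\|_{(3/2)}\le(j/L)^d$. Thus Lemma~\ref{lem:crude} applies to $f=j^{-d}L^{d-4}\chi*\psi$. Applying H\"older's inequality to the measure $\E\sum_K$, we obtain
\begin{align*}
\sum_x\psi(x)R_{j,L}(x)&\le e^4j^dL^{4-d}\,\frac1{j!}\,\E\sum_Kf(K)Z_{L'}(K)^j\\
&\le e^4j^dL^{4-d}(j+1)\bigl(U_{j+1}^f\bigr)^{1/(j+1)}\bigl(U_{j+1,L'}\bigr)^{j/(j+1)}\\
&\preceq j^{d+1}L^{-2}u_{j+1}(L')^{j/(j+1)}.\qedhere
\end{align*}
\end{proof}

We now argue as for an approximately subadditive sequence \cite{dBE}.

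\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix $\sigma_1\in(\bar\rho,\sigma)$, and choose $D\ge0$ such that $\limsup_Lu_k(L)<e^D\sigma_1^k$ for every $k\ge2$. Let $J\ge4$ be an integer. Choose $L_0$ so that $\bar u_k:=\sup_{L\ge L_0}u_k(L)$ is at most $e^D\sigma_1^k$ for $2\le k\le J$. Each $\bar u_k$ is finite by Lemma~\ref{lem:crude}.

Let $\delta_n$ be the least $\delta\ge0$ such that $\bar u_k\le e^D(\sigma_1e^\delta)^k$ for all $2\le k\le n$. Thus $\delta_J=0$. Suppose that $n<k\le2n-2$, so that every index in \eqref{eq:rec3} satisfies $i_a+1\le n$. Then \eqref{eq:rec3}, H\"older's inequality, and Lemma~\ref{lem:root} give
\[
\bar u_k\preceq k^{3d+5}\max_{i_1,i_2,i_3}\prod_{a=1}^3\bar u_{i_a+1}^{\,i_a/(i_a+1)}\le k^{3d+5}e^{3D}\bigl(\sigma_1e^{\delta_n}\bigr)^k.
\]
It follows that $\delta_{2n-2}-\delta_n\preceq(D+\log n)/n$. Summing along $n=2^i(J-2)+2$ yields
\[
\sup_n\delta_n\preceq\frac{D+\log J}{J}.
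\]
Since $D$ does not depend on $J$, we may take $J$ so large that $\sup_n\delta_n\le\log(\sigma/\sigma_1)$.
\end{proof}

The lower bound will need one further estimate. It says that weighting clusters exponentially by their size changes the two-point function only slightly. For $\sigma>\bar\rho$, define
\[
V(x)=\sum_{k\ge1}\sigma^{-k}R_k(x),\qquad H(x,y)=\sum_{k\ge1}\sigma^{-k}R_k(x,y).
\]
The kernel $H$ is symmetric.

\begin{lemma}[The weighted two-point function]\label{lem:tilt}
Let $\sigma>\bar\rho$. Then $\|V\|_{(3/2)}\le C_\sigma L^{-2}$ and $[H]\le C_\sigma L^{-1/4}$ for all sufficiently large $L$.
\end{lemma}

\begin{proof}
Fix $\sigma_1\in(\bar\rho,\sigma)$. Apply Proposition~\ref{prop:upper} with a parameter in $(\bar\rho,\sigma_1)$, followed by Lemma~\ref{lem:root}. For large $L$ this gives
\begin{equation}\label{eq:rooted}
\|R_k\|_{(3)}\le C_\sigma\sigma_1^kL^{-2}\qquad\text{for every }k\ge1.
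\end{equation}
Let $t_k=L^2\sigma_1^{-k}\|R_k\|_{(3/2)}$. The last bound in \eqref{eq:young} gives $t_1\le C_\sigma$. In each term of \eqref{eq:rec1}, estimate the factor with the smaller index in $\|\cdot\|_{(3/2)}$ and the other factor by \eqref{eq:rooted}. The last bound in \eqref{eq:young} then yields
\[
t_k\le C_\sigma k\max_{1\le i\le k/2}t_i.
\]
Hence $t_k\le\exp[C_\sigma\log^2(2k)]$, and the bound on $V$ follows.

Now regard $V$ as a diagonal kernel and put $T=\tau+H$. Summing \eqref{eq:rec2} over $k$ gives $H\le TV\tau$. Substituting this inequality into itself gives $H\le\tau V\tau+TV\tau V\tau$. By Minkowski's inequality,
\begin{equation}\label{eq:Hbound}
[H]\le\Bigl(1+\sup_x\sum_wT(x,w)V(w)\Bigr)[\tau V\tau].
\end{equation}

We bound the first factor. Write $V=C_\sigma L^2f$, where $\|f\|_{(3/2)}\le L^{-4}$. By H\"older's inequality, Lemma~\ref{lem:crude}, and \eqref{eq:rooted},
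\[
\sum_wT(x,w)f(w)=\sum_{k\ge0}\frac{\E[f(K_x)Z(K_x)^k]}{\sigma^kk!}
\le\sum_{k\ge0}\frac{k+1}{\sigma^k}R^f_{k+1}(x)^{\frac1{k+1}}R_{k+1}(x)^{\frac k{k+1}}\le C_\sigma L^{-2}.
\]
Thus the first factor in \eqref{eq:Hbound} is at most $C_\sigma$.

For the second factor, \eqref{eq:conv} gives $\tau V\tau(x,y)\le C_\sigma L^{-2}\langle x-y\rangle^{4-d}$. Every $w$ is at distance at least $\|x-y\|_\infty/2$ from $x$ or from $y$, so we also have
\[
\tau V\tau(x,y)\preceq\langle x-y\rangle^{2-d}\|\tau*V\|_\infty\le C_\sigma\langle x-y\rangle^{2-d}.
\]
A weighted geometric mean of these two bounds gives $\tau V\tau(x,y)\le C_\sigma L^{-1/4}\langle x-y\rangle^{9/4-d}$. The function $\langle x\rangle^{9/4-d}$ is in $\ell^{3/2}$ because $d\ge7$, and the proof is complete.
\end{proof}

\section{Lower bounds}

In this section we reverse \eqref{eq:rec3}. We treat the two boundary conditions together by setting either $D_L=\Z^d$ for every $L$ or $D_L=\Lambda_L$ for every $L$. A hat indicates that a quantity is defined using the clusters of the configuration restricted to $D_L$, with $\hat R_j=0$ outside $D_L$. Note that $\hat R_j\le R_j$ and $\hat u_k\le u_k$.

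\begin{prop}\label{prop:lower}
There exists a constant $b>0$ such that the following holds. Let $\sigma>\bar\rho$, let $0<\beta<\sigma$, and suppose that $k_0\ge2$ satisfies
\[
\liminf_{L\to\infty}\hat u_{k_0}(L)>bk_0\beta^{k_0-3/2}.
\]
Put $k_n=3^n(k_0-\frac32)+\frac32$. Then, for all sufficiently large $L$,
\[
\hat u_{k_n}(L)\ge bk_n\beta^{k_n-3/2}\qquad\text{for every $n$ such that }k_n\le\frac{\log L}{15\log(\sigma/\beta)}.
\]
\end{prop}

We will place three distinct clusters close together and join them by a local modification. Separating clusters by a large constant distance to make the triangle diagram small is a classical device \cite{AN,BA}. The difficulty here is to do it for moments of growing order.

Using \eqref{eq:conv}, fix an integer $m$ such that $\tau*\tau*\tau(x)\le1/6$ whenever $\|x\|_\infty\ge m$. Let $h_1=-me_1$, $h_2=0$, and $h_3=me_1$. Let $j\ge1$, $w\in D_L$, and $\bz^a\in(\Lambda_L+h_a)^j$ for $a=1,2,3$. We define $\mathscr A(w,\bz^1,\bz^2,\bz^3)$ to be the event that
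\begin{itemize}
\item the clusters of $w+h_1$, $w+h_2$, and $w+h_3$ in $\Z^d$ are distinct, and
\item for each $a$, every point of $\bz^a$ is connected to $w+h_a$ inside $D_L+h_a$.
\end{itemize}
We give each $j$-tuple the \textbf{weight} $L^{-4j}/j!$, and set
\[
\Sigma=\frac{L^{-12j}}{(j!)^3}\sum_{w\in D_L}\sum_{\bz^1,\bz^2,\bz^3}\P\bigl(\mathscr A(w,\bz^1,\bz^2,\bz^3)\bigr).
\]
Proposition~\ref{prop:lower} will follow from the next two lemmas.

\begin{lemma}[Three distinct clusters]\label{lem:distinct}
Let $\sigma>\bar\rho$. For all sufficiently large $L$ and every $j\ge1$,
\[
\Sigma\ge\tfrac12\|\hat R_j\|_3^3-C_\sigma\sigma^{3j}L^{d-6-1/4}.
\]
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
We have $\Sigma\preceq jL^{d-6}\hat u_{3j}(L+m)$ for every $1\le j\le L$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:distinct}]
We begin with two estimates for a single configuration. Define $F=F_0+F_1$, where
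\[
F_0(w,y)=\tau(w,y)\hat R_j(y),\qquad F_1(w,y)=\sum_{i=1}^{j-1}R_{j-i}(w,y)R_i(y).
\]
Let $\bz\in\Lambda_L^j$, and suppose that $(w,\bz)$ has a skeleton inside $D_L$ that passes through $y$. Cutting the skeleton at $y$ leaves some number $i\ge1$ of the points of $\bz$ on the side away from $w$. By the BK inequality, the expected total weight of such tuples is at most $F(w,y)$. The term $F_0$ accounts for the case $i=j$.

Next suppose that $\bz$ is connected to $w$ inside $D_L$ and that $y\in K_w$. Follow an open path from $y$ until it first meets a skeleton for $(w,\bz)$ inside $D_L$, say at $x$, and cut at $x$. By the BK inequality, the expected total weight of such tuples is at most $\sum_xF(w,x)\tau(x,y)$.

Now fix $w\in D_L$. Let $\omega_1,\omega_2,\omega_3$ be independent critical configurations, and let $K_a'$ be the cluster of $w+h_a$ in $\omega_a$. Put $K^1=K_1'$. Let $K^2\subseteq K'_2$ be the cluster of $w+h_2$ in $\omega_2$ after the vertices of $K^1$ are deleted, with $K^2=\emptyset$ if $w+h_2\in K^1$. Define $\omega$ by using $\omega_1$ on the edges touching $K^1$, using $\omega_2$ on the remaining edges touching $K^2$, and using $\omega_3$ on all other edges. Exploring $K^1$ and then $K^2$ shows that $\omega$ is a critical configuration.

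Consider the triples of tuples such that, for each $a$, the tuple $\bz^a$ is connected to $w+h_a$ in $\omega_a$ inside $D_L+h_a$. Their expected total weight is $\hat R_j(w)^3$. Choose a skeleton for each of the three connections. If the $a'$th skeleton avoids $K_a'$ for every $a<a'$, then $\omega\in\mathscr A(w,\bz^1,\bz^2,\bz^3)$. A union bound over $a<a'$ and over the point of intersection, together with the two estimates above, therefore gives
\begin{equation}\label{eq:incl}
\Sigma\ge\|\hat R_j\|_3^3-\sum_{a<a'}\sum_{w,x,y}\hat R_j(w)F(w,x)\,\tau(x+h_a,y+h_{a'})\,F(w,y).
\end{equation}

Expand both factors $F$. In the term containing $F_0$ twice, fix $x-w$ and $y-w$ and apply H\"older's inequality to the sum over $w$. For each of the three pairs $a<a'$, this term is at most
\[
\|\hat R_j\|_3^3\;\tau*\tau*\tau(h_{a'}-h_a)\le\tfrac16\|\hat R_j\|_3^3.
\]
For the other terms we use the bounds
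\[
\hat R_j\le\sigma^jV,\qquad F_0(w,x)\le\sigma^j\tau(w,x)V(x),\qquad F_1(w,x)\le\sigma^jH(w,x)V(x).
\]
By \eqref{eq:triangle} and Lemma~\ref{lem:tilt}, their total contribution is at most
\[
3\sigma^{3j}\|V\|_3^3\,[\tau]\bigl(2[\tau][H]+[H]^2\bigr)\le C_\sigma\sigma^{3j}L^{d-6-1/4}.
\]
The claim now follows from \eqref{eq:incl}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Let $\bz\in\Lambda_{L+m}^{3j}$, and let $\pi$ be a colouring of its coordinates that uses each of the colours $1,2,3$ exactly $j$ times. For $w\in D_L$ let $\Gamma_w=w+\Lambda_m$, which is contained in $D_{L+m}$. Let $\mathscr B(w,\bz,\pi)$ be the event that
\begin{enumerate}
\item[(i)] every $z_i$ is connected to $\Gamma_w$ inside $D_{L+m}$;
\item[(ii)] equal points have equal colours, and every open path between points of different colours visits $\Gamma_w$;
\item[(iii)] every edge with both endpoints in $\Gamma_w$ is open.
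\end{enumerate}
The event $\mathscr A$ for the three colour classes implies (i) and (ii). These two conditions are independent of (iii), and (iii) has a positive probability that depends only on the lattice. Since there are $(3j)!/(j!)^3$ colourings, we deduce that
\begin{equation}\label{eq:surgery}
(3j)!\,L^{12j}\,\Sigma\preceq\sum_{\bz}\E\,\#\bigl\{(w,\pi):\mathscr B(w,\bz,\pi)\text{ occurs}\bigr\}.
\end{equation}
If the set on the right is non-empty then all the points of $\bz$ are connected inside $D_{L+m}$. We claim that this set always has $O(j)$ elements.

First fix $w$. By (i), each $z_i$ lies either in $\Gamma_w$ or in an open component of $\Z^d\setminus\Gamma_w$ adjacent to $\Gamma_w$. The number of such vertices and components is bounded. By (ii), each of them carries at most one colour. Hence the number of possible $\pi$ is bounded.

Next consider any finite set of possible values of $w$ whose boxes $\Gamma_w$ are disjoint. These boxes are fully open and lie in the cluster containing $\bz$. Choose a spanning tree of this cluster that contains a spanning tree of each box, and contract each box to a vertex. The result is a tree. Given one of the boxes and a colouring that goes with it, pick one point of each colour. By (ii), the tree path between any two of these points passes through the contracted box. That box is therefore the median of the three points. In a tree, the median of three out of $3j$ marked vertices is either a marked vertex or a branch point of the subtree that they span. There are at most $6j$ such vertices. Since each box meets boundedly many others, there are $O(j)$ possible values of $w$, proving the claim.

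Thus the right side of \eqref{eq:surgery} is at most a constant multiple of
\[
j\,(3j)!\,(L+m)^{12j+d-6}\,\hat u_{3j}(L+m).
\]
The lemma follows because $(1+m/L)^{12j+d-6}\preceq1$ for $j\le L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We have $\sum_{w\in\Lambda_L}\hat R_j(w)=(j+1)L^{d-2}\hat u_{j+1}(L)$. Jensen's inequality therefore gives $\|\hat R_j\|_3^3\succeq L^{d-6}\hat u_{j+1}(L)^3$. Apply Lemmas~\ref{lem:distinct} and \ref{lem:glue} with $j=k-1$. We find a constant $C_0$, depending only on the lattice, such that
\begin{equation}\label{eq:triple}
\hat u_k(L)^3\le C_0k\,\hat u_{3k-3}(L+m)+C_\sigma\sigma^{3k}L^{-1/4}
\end{equation}
for all large $L$ and every $2\le k\le L$. Put $b=\sqrt{3C_0}$.

Let $L$ be large and suppose that $(\sigma/\beta)^{3k_n}\le L^{1/5}$. Then $n\le k_n=O(\log L)$, so the scales $L_i=L-(n-i)m$ lie in $[L/2,L]$ for $0\le i\le n$. We prove by induction on $i$ that
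\[
\hat u_{k_i}(L_i)\ge bk_i\beta^{k_i-3/2}.
\]
The case $i=0$ holds by hypothesis. Suppose that the bound holds for some $i<n$, and apply \eqref{eq:triple} at scale $L_i$ with $k=k_i$. Since $L^{1/5-1/4}\to0$, the last term is at most half of the left side. Since $k_{i+1}=3k_i-3$, we obtain
\[
\hat u_{k_{i+1}}(L_{i+1})\ge\frac{b^3k_i^3\beta^{3k_i-9/2}}{2C_0k_i}=\tfrac32bk_i^2\beta^{k_{i+1}-3/2}\ge bk_{i+1}\beta^{k_{i+1}-3/2}.
\]
This completes the induction, and the case $i=n$ is the claim.
\end{proof}

\section{The largest cluster}

In this section we pass from moments to tails and prove the two theorems. Define a measure on $(0,\infty)$ by
\[
\nu_L(I)=L^{6-d}\,\E\,\#\{K:Z(K)\in I\},
\]
and define $\hat\nu_L$ in the same way using the clusters in $D_L$. The $k$th moments of these measures are $k!\,u_k(L)$ and $k!\,\hat u_k(L)$. By Proposition~\ref{prop:upper}, for every $\sigma>\bar\rho$ and all large $L$,
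\begin{equation}\label{eq:expmoment}
\int z^2e^{z/\sigma}\,d\nu_L(z)\le C_\sigma.
\end{equation}
It follows that
\begin{equation}\label{eq:maxupper}
\P(M_L\ge\lambda L^4)\le L^{d-6}\nu_L[\lambda,\infty)\le C_\sigma L^{d-6}e^{-\lambda/\sigma}\qquad\text{for every }\lambda\ge1.
\end{equation}

In the other direction, let $\lambda\ge1$ and $L\ge2$, and let $N$ be the number of clusters in $D_L$ with $Z(K)\ge\lambda$. Distinct clusters use disjoint edges, so the BK inequality gives $\P(N\ge n)\le\P(N\ge1)^n$. Summing over $n$ gives $\E N\le\P(N\ge1)/\P(N=0)$. Hence
\begin{equation}\label{eq:maxlower}
\P(N=0)\le\bigl(L^{d-6}\hat\nu_L[\lambda,\infty)\bigr)^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Take $D_L=\Lambda_L$. We first check that $\liminf_L\hat u_2(L)>0$. By \eqref{H1} and Lemma~\ref{lem:crude}, we have $\E|K_0\cap\Lambda_r|\succeq r^2$ and $\E|K_0\cap\Lambda_r|^2\preceq r^6$. The Cauchy--Schwarz inequality and \eqref{eq:arm} then give
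\[
\E\bigl[|K_0\cap\Lambda_r|\,\mathbf 1(K_0\subseteq\Lambda_{L/2})\bigr]\ge c_1r^2-C_1r^3/L.
\]
Taking $r$ to be a small multiple of $L$ makes the right side of order $L^2$. Thus every point of $\Lambda_{L/2}$ has a cluster in $\Lambda_L$ of expected size $\succeq L^2$, so that $\hat u_2(L)\succeq1$ for large $L$.

We may therefore apply Proposition~\ref{prop:lower} with $k_0=2$, with $\sigma=\bar\rho+1$, and with a small constant $\beta\in(0,1)$. Let $\eps>0$ be a small constant. For large $L$ we obtain an integer $k\in[\frac\eps3\log L,\eps\log L]$ such that $\hat u_k(L)\ge\beta^k$.

Put $\lambda=\beta k/(2e)$, so that $\lambda^k\le2^{-k}k!\beta^k$. For large $L$,
\[
\int_{z<\lambda}z^k\,d\hat\nu_L\le2\lambda^{k-2}u_2(L)\le\tfrac12k!\beta^k.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:crude},
\[
\hat\nu_L[\lambda,\infty)\ge\frac{(k!\beta^k/2)^2}{(2k)!\,u_{2k}(L)}\ge e^{-C_2k},
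\]
where $C_2$ does not depend on $\eps$. Taking $\eps\le1/(2C_2)$ and applying \eqref{eq:maxlower}, we find $c>0$ such that $\P(M_L^\circ<cL^4\log L)\le L^{-1/2}$ for large $L$.

By \eqref{eq:maxupper}, there is a constant $C$ such that $\P(M_L>CL^4\log L)\le L^{-1}$ for large $L$. Now apply the Borel--Cantelli lemma along $L=2^n$. Since $M_L$ and $M_L^\circ$ are increasing in $L$, the theorem follows after adjusting the constants.
\end{proof}

For Theorem~\ref{thm:constant} we need the growth rate of the limiting moments.

\begin{lemma}\label{lem:limit}
Suppose that \eqref{H2} holds. Then $u_k=\lim_{L\to\infty}u_k(L)$ exists for every $k\ge2$. Moreover $0<\theta_d<\infty$ and $u_k^{1/k}\to A^2B/\theta_d$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Define functions on $\R^d$ by
\[
r_1=g*\mathbf 1_Q,\qquad r_k=\frac12\sum_{i=1}^{k-1}g*(r_ir_{k-i}).
\]
The function $(1+|x|)^{4-2d}$ is integrable, and its convolution with $g$ is $O((1+|x|)^{2-d})$. By induction $r_k(x)=O_k((1+|x|)^{2-d})$. The integral over $Q^k$ of the sum over trees in \eqref{H2} equals $(k-1)!\int_Qr_{k-1}$, and in particular is finite. By scaling, the integral over $(2Q)^k$ is also finite.

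Apply the BK inequality to all the paths of a skeleton and use \eqref{H1}. This shows that the expression under the limit in \eqref{H2} is bounded, uniformly in $L$, by a constant $C_k$ times this sum over trees. Dominated convergence gives
\[
u_k=\frac{A^{2k-3}B^{k-2}}k\int_Qr_{k-1}.
\]

Let $\gamma_k=\inf_Qr_k>0$. Since $g$ is bounded below on $Q-Q$, we have $\gamma_{i+j}\succeq\int_Qr_ir_j\succeq\gamma_i\gamma_j$. By Fekete's lemma, $\gamma_k^{1/k}$ converges to some $\gamma\in(0,\infty]$. The same inequality with $i=1$ gives $\gamma_k\preceq\int_Qr_k\preceq\gamma_{k+1}$. Hence $(\int_Qr_k)^{1/k}\to\gamma$, and $\gamma<\infty$ by Lemma~\ref{lem:crude}.

It remains to show that $\gamma=1/\theta_d$. The function $v_\theta=\sum_k\theta^kr_k$ satisfies \eqref{eq:pde} with values in $[0,\infty]$. If $\theta\gamma<1$ then it is a Green potential that is finite at some point, and so it is locally integrable. Conversely, induction on $n$ shows that every non-negative solution of \eqref{eq:pde} dominates $\sum_{k\le n}\theta^kr_k$. Such a solution can be integrable on $Q$ only if $\theta\gamma\le1$.
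\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Take $D_L=\Z^d$. By Lemma~\ref{lem:limit} we have $\bar\rho=\rho$. Let $\lambda=\lambda_L\to\infty$ satisfy $\lambda\le a\log L$ for some constant $a$. We prove that
\begin{equation}\label{eq:tail}
\nu_L[\lambda,\infty)=\exp\bigl[-(1+o(1))\lambda/\rho\bigr].
\end{equation}
The upper bound follows from \eqref{eq:maxupper}.

For the lower bound, fix $\delta\in(0,1/5)$. Choose $\beta<\rho<\sigma$ such that
\[
\eta:=\log(\sigma/\beta)\le\min\bigl\{\delta^2/8,\ \rho/(30a)\bigr\}.
\]
By Lemma~\ref{lem:limit}, if $J$ is large then every integer $k_0\in[J,3J]$ satisfies the hypothesis of Proposition~\ref{prop:lower}. For large $J$, consecutive elements of the set
\[
\bigl\{3^n(k_0-\tfrac32)+\tfrac32:n\ge0,\ J\le k_0\le3J\bigr\}
\]
have ratio at most $1+\delta$. For large $L$ we may therefore pick $k$ in this set such that $\ell=k-2$ satisfies
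\[
\lambda\le(1-\delta)\sigma\ell\le(1+2\delta)\lambda.
\]
Then $k\le2\lambda/\rho\le(\log L)/(15\eta)$. Proposition~\ref{prop:lower} gives $\int z^k\,d\nu_L\ge k!\beta^k$ for large $L$.

Let $I=[(1-\delta)\sigma\ell,(1+\delta)\sigma\ell]$, so that $I\subseteq[\lambda,\infty)$. Since $t-1-\log t\ge\delta^2/4$ whenever $|t-1|\ge\delta$, every $z\notin I$ satisfies
\[
z^\ell e^{-z/\sigma}\le(\sigma\ell/e)^\ell e^{-\delta^2\ell/4}\le\ell!\,\beta^\ell e^{-\delta^2\ell/8}.
\]
By \eqref{eq:expmoment}, for large $L$,
\[
\int_{z\notin I}z^k\,d\nu_L\le C_\sigma\,\ell!\,\beta^\ell e^{-\delta^2\ell/8}\le\tfrac12k!\beta^k.
\]
We deduce that
\[
\nu_L[\lambda,\infty)\ge\nu_L(I)\ge\frac{k!\beta^k}{2((1+\delta)\sigma k)^k}\ge\tfrac12e^{-(1+\delta+\eta)k}\ge\exp\bigl[-(1+O(\delta))\lambda/\rho\bigr].
\]
Since $\delta$ was arbitrary this proves \eqref{eq:tail}, which is the final assertion of the theorem.

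Finally, let $\eps\in(0,1)$ and take $\lambda=(1\pm\eps)(d-6)\rho\log L$. Then \eqref{eq:maxupper}, \eqref{eq:maxlower}, and \eqref{eq:tail} give
\[
\P\left(\Bigl|\frac{M_L}{(d-6)\rho L^4\log L}-1\Bigr|>\eps\right)\le L^{-\eps(d-6)+o(1)}.
\]
These bounds are summable along $L=(1+\eps)^n$. The almost sure limit follows from the Borel--Cantelli lemma and the monotonicity of $M_L$, on letting $\eps\downarrow0$.
\end{proof}

\end{document}
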